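\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumptions}[theorem]{List}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}\newcommand{\bm}{\mathbf m}
\newcommand{\one}{\mathbf 1}\newcommand{\vk}{\varkappa}
\DeclareMathOperator{\Lim}{Lim}\DeclareMathOperator{\dv}{div}

\title{The Einstein--Smoluchowski limit for a Brownian particle\\ of fixed mass in an ideal gas and a microscopic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
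\maketitle

\begin{abstract}
We study a ball in $\R^d$, $d\ge2$, that collides elastically with an infinite ideal gas and moves in a periodic or stationary ergodic potential. The evolution is Newtonian, all recollisions are kept, and no microscopic parameter is scaled. The ball is only required to be $10^5$ times heavier than an atom. When a slowly varying external potential is added, we show that the diffusively rescaled position converges to the solution of the Smoluchowski equation. The diffusion matrix is positive definite, and the mobility is this matrix divided by the temperature. This gives the Einstein relation for a weak constant force. The main part of the analysis is a Liouville theorem for the deterministic flow, obtained by using very fast atoms to steer the ball.
\end{abstract}

\section{Introduction}

The Smoluchowski equation is the coarsest of the classical descriptions of a Brownian particle~\cite{Nelson}. Only the position is retained. It diffuses, and it drifts with a velocity proportional to the applied force. Einstein~\cite{Einstein} argued that the constant of proportionality, the mobility, is the diffusion constant divided by the temperature. The Ornstein--Uhlenbeck process and the linear Boltzmann equation are successively finer descriptions, and beneath them lies the Hamiltonian motion of the particle and the gas. For a given particle in a given gas only the Smoluchowski picture can become exact, since the other two need a mass ratio or a density that tends to zero.

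Most derivations from mechanics take such a limit. The Ornstein--Uhlenbeck process was obtained for a heavy particle in an ideal gas in~\cite{Holley,DGL}. Longer times and external potentials were treated in one dimension in~\cite{ST,CalDurr}, still with a diverging mass ratio. Low density and weak coupling limits are the subject of~\cite{BGSR,BLB}. At fixed parameters there are the solvable model of equal masses on the line~\cite{Spitzer}, variance bounds for unequal masses~\cite{SS}, and ergodic theorems for a particle confined by a barrier~\cite{ET}. The Einstein relation is known for many stochastic models~\cite{LR} and for a thermostatted billiard~\cite{CELS}. The closest mechanical result that we know of is~\cite{BS}. It concerns a rod in a planar gas whose velocities along the rod are bounded away from zero, so that every atom leaves for good within a bounded time.

Clark and Dubois~\cite{CD} asked how a microscopic periodic potential affects a Brownian particle. They took a linear Boltzmann equation on the line as a substitute for a three-dimensional mechanical system and sent the mass ratio to its limit. In that regime they found that the potential has no effect to first order. For a Langevin equation in a periodic or random potential, the long-time limit is a Brownian motion with an effective covariance~\cite{PV}.

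In this article we start from the mechanical system itself and pass directly to the Smoluchowski equation. The gas is Maxwellian. The mass, the radius, the density, the temperature and the microscopic potential all stay fixed. We know of no earlier derivation of the response to an external force in this setting.

\subsection{Model and results}

A ball of mass $M$ has center $Q_t\in\R^d$ and velocity $V_t$. It is surrounded by point atoms of mass $m$, which move freely except for elastic collisions with the ball. Between collisions
\begin{equation}\label{Newton}
M\frac{dV_t}{dt}=-\nabla U(Q_t)-\eps(\nabla W)(Y_0+\eps Q_t).
\end{equation}
Here $U$ is the microscopic potential and $W$ is the macroscopic one. The point $Y_0$ is the macroscopic location of the microscopic origin. We write $X_t=Q_t-Q_0$. The radius of the ball and the constants $\rho,\beta,a>0$ below are arbitrary.

\begin{assumptions}\label{Assume}\text{ }
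\begin{enumerate}
\item $d\ge2$ and $M\ge10^5m$.
\item $U$ is a random $C^2$ function, and $U,\nabla U,\nabla^2U$ are bounded by a constant. Its law $\mathbf P$ is stationary and ergodic under the shifts in $a\Z^d$. For example, $U$ may be a deterministic periodic function.
\item $W$ is $C^2$ with bounded first and second derivatives.
\item $(Y_0,Q_0,V_0)$ is independent of $U$ and has a density on $\R^d\times[0,a)^d\times\R^d$ that does not depend on $\eps$. Given these variables, the atoms form a Poisson process outside the ball, with spatial density $\rho$ and Maxwellian velocities at inverse temperature $\beta$.
\end{enumerate}
\end{assumptions}

By \emph{equilibrium} we mean the case in which $\eps=0$, the pair $(U,Q_0)$ has law proportional to $e^{-\beta U(Q)}\mathbf P(dU)dQ$ with $Q\in[0,a)^d$, and $V_0$ is an independent Maxwellian. The first theorem identifies the transport coefficient, and the second is our main result.

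\begin{theorem}\label{ThmD}
In equilibrium the limits
\[
D=\lim_{\lambda\searrow0}\int_0^\infty e^{-\lambda t}\,\E[V_0\otimes V_t]\,dt=\lim_{t\to\infty}\frac1{2t}\E[X_t\otimes X_t]
\]
exist and agree. The matrix $D$ is symmetric and positive definite.
\end{theorem}

\begin{theorem}\label{ThmMain}
As $\eps\searrow0$ the process $Y^\eps_t=Y_0+\eps Q_{t/\eps^2}$ converges in law, uniformly on bounded time intervals, to the solution of
\[
dY_t=-\beta D\,\nabla W(Y_t)\,dt+\sqrt{2D}\,d\mathbf B_t
\]
starting from $Y_0$, where $\mathbf B$ is an independent standard Brownian motion.
\end{theorem}

Taking $W(y)=-\mathsf F\cdot y$ gives the Einstein relation in the scaling of Lebowitz and Rost~\cite{LR}.

\begin{corollary}
Under the constant force $\eps\mathsf F$, the process $\eps X_{t/\eps^2}$ converges in law to $\beta D\mathsf F\,t+\sqrt{2D}\,\mathbf B_t$.
\end{corollary}

\subsection{Further discussion}

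\subsubsection{Features of the model}

The only randomness is in the initial state and in $U$, and the convergence is with respect to their joint law. The force $\eps\nabla W$ changes the microscopic trajectory completely long before the time $\eps^{-2}$. The driven and undriven path laws are mutually singular when the force is a nonzero constant. Hence the Einstein relation cannot be read off from a central limit theorem by a Girsanov formula.

Some cases are left open. We do not treat $d=1$ or light balls. We obtain no rate of convergence, and we do not take $t\to\infty$ at a fixed nonzero force.

\subsubsection{Rough picture of the memory}

An atom that has touched the ball returns after a time $t$ only if its velocity is close to the mean velocity of the ball over that time. So the long memory is carried by slow atoms. The number of atoms that collide both before and after a given instant is roughly $\int_0^\infty\!\int_0^\infty(1+s+t)^{-d}ds\,dt$, and in the plane this diverges. We therefore do not look for the regeneration structure that Nummelin splitting provides in~\cite{CD}.

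Very fast atoms behave in the opposite way. An atom of speed $K$ occurs with probability about $e^{-\beta mK^2/2}$, while the ball can keep up with it only with probability about $e^{-\beta MK^2/2}$. These atoms collide once and act as a thermostat. This is the only use that we make of the mass ratio.

\subsubsection{Techniques and strategy of the proof}

We study the resolvent $H$ of a function of the ball's position, conditioned on the past. An energy identity controls the variation of $H$ along the flow. We then compare the values of $H$ at states that are not connected by the flow:
\begin{enumerate}
\item An atom that was never near the ball, or never will be, can be inserted or deleted at a controlled cost.
\item Inserting a fast atom before its collision and deleting it afterwards changes $V$ and nothing else.
\item Repeated changes of $V$ hold the ball in place while other atoms fly off.
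\item The ball can then be translated through the gaps between the slow atoms. This takes it away from any given slow atom.
\end{enumerate}
These moves show that every limit of the increments of $H$ is determined by its mean spatial slope. This is the Liouville theorem, and it identifies the macroscopic current.

Several tools are borrowed. The first move is a quantitative form of Hopf's argument~\cite{Hopf}. The moment bounds use forward and backward martingales as in~\cite{LZ}, an idea related to the counting argument of~\cite{SS}. Resolvents and correctors are used as in~\cite{KV,PV}. The translation step follows the treatment of correctors on percolation clusters~\cite{BB}, and the last step is a two-scale convergence argument~\cite{Allaire}.

\subsubsection{The unit conventions and organization of the article}

We choose units in which $m$, $\beta$ and the radius equal one. We also write $a=1$; another value only changes the constants and the cell size in Sect.~\ref{SecSlow}. Sums over dyadic numbers run over $1,2,4,\dots$. Constants $C$ may depend on $d,M,\rho$ and on the $C^2$ bounds of the potentials, but never on $\eps$ or on the resolvent parameter $\lambda$.

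\begin{itemize}
\item Section~\ref{SecDyn} describes the stationary dynamics, and Sect.~\ref{SecMom} bounds the displacement.
\item Sections~\ref{SecFast} and~\ref{SecSlow} bound the dependence of $H$ on the fast and on the slow atoms.
\item Section~\ref{SecLiou} contains the Liouville theorem and the proof of Thm.~\ref{ThmD}.
\item Section~\ref{SecConv} contains the proof of Thm.~\ref{ThmMain}.
\item Routine proofs are placed in Sect.~\ref{SecMisc}, and ergodicity is proved in Appx.~\ref{AppErg}.
\end{itemize}

\section{The stationary dynamics}\label{SecDyn}

Until the end of Sect.~\ref{SecConv} we take $W$ to be a function on a torus $\T$, and we write $\theta\in\T$ in place of $Y_0$. A state is $\omega=(\theta,U,Q,V,\eta)$, where $\eta$ is the set of phase points $(x,v)$ of the atoms. We write $\omega=(V,\varpi)$ to single out the velocity. The shift by $y\in\Z^d$ is
\[
\tau_y\omega=(\theta+\eps y,\,U(y+\cdot),\,Q-y,\,V,\,\eta-y).
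\]
Events and observables are invariant under these shifts unless we say otherwise, and we normally take $Q\in[0,1)^d$. Under $\PP=\PP^\eps$ the triple $(\theta,U,Q)$ has law proportional to $e^{-U(Q)-W(\theta+\eps Q)}d\theta\,\mathbf P(dU)\,dQ$, the velocity $V$ is $N(0,M^{-1}I)$, and $\eta$ is Poisson outside the ball. The flow is $\Phi_t=\Phi^\eps_t$, with $\eps\in[0,1]$. For $\eps=0$ the variable $\theta$ plays no role, and it has law $\nu\propto e^{-W}d\theta$.

Let $z=(Q+\mathbf n,v)$ be an atom on the surface with $\upsilon:=(V-v)\cdot\mathbf n>0$. The outgoing velocities are
\[
V^*=V-\frac{2\upsilon}{M+1}\mathbf n,\qquad v^*=v+\frac{2M\upsilon}{M+1}\mathbf n,
\]
so that $v\cdot\mathbf n=V\cdot\mathbf n-\upsilon$ and $v^*\cdot\mathbf n=V^*\cdot\mathbf n+\upsilon$. The collision flux is
\[
\hat\kappa(d\omega,dz)=\PP(d\omega)\,\rho\,\upsilon_+(2\pi)^{-d/2}e^{-|v|^2/2}d\mathbf n\,dv .
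\]
We call $(V,V^*,\varpi)$ an \emph{edge}. The image of $\hat\kappa$ on edges is $\kappa=\PP(d\omega)k(V,V^*)dV^*$, where
\begin{equation}\label{kernel}
k(V,V^*)=c\,\upsilon^{2-d}e^{-(V\cdot\mathbf n-\upsilon)^2/2},\qquad \upsilon=\tfrac12(M+1)|V-V^*| .
\end{equation}
By conservation of energy, $\kappa$ is symmetric in $V$ and $V^*$. Define
\[
\Lambda^{\rm p}=\sup_{t<0}|X_t/t|,\qquad \Lambda^{\rm f}=\sup_{t>0}|X_t/t|,\qquad\Lambda=\max(\Lambda^{\rm p},\Lambda^{\rm f})\ge|V| .
\]
The following standard facts are proved in Sect.~\ref{SecMisc}.

\begin{proposition}\label{Basics}\text{ }
\begin{enumerate}
\item The flow exists a.s.\ and preserves $\PP$. It is reversed by reversing all velocities. Collisions are isolated and transversal.
\item Let $z$ denote the incoming atom at a collision. Then, for $g\ge0$,
\[\E\sum_{\text{collisions }t}g(t,\omega_{t-}\setminus z,z)=\int dt\int g(t,\omega,z)\,d\hat\kappa.\]
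\item $\PP[\Lambda>K]\le2^{1+d/2}e^{-MK^2/4}$ and $\PP[\sup_{[0,1]}|V_t|>K]\le Ce^{-MK^2/4}$. The number $\mathcal N$ of distinct atoms hit during $[0,2]$ has all moments bounded.
\item As $\eps\searrow0$ we have $\Phi_t^\eps\to\Phi^0_t$ in probability, and the trajectories converge uniformly on bounded intervals.
\end{enumerate}
\end{proposition}

For $K\ge1$ let $\mathcal E_K$ be the set of edges with $|V|,|V^*|\le K$ and $3K\le\upsilon\le\frac92K$. On $\mathcal E_K$ we have $v\cdot\mathbf n\le-2K$ and $v^*\cdot\mathbf n\ge2K$. Therefore:
\begin{equation}\label{escape}
\text{if }\Lambda^{\rm p}(V,\varpi)\le K,\text{ then $z$ is at distance at least $1+Kr$ from $Q_{-r}$ for all }r>0 .
\end{equation}
In that case $z$ has no effect on the past. The same holds for the outgoing atom and the future if $\Lambda^{\rm f}(V^*,\varpi)\le K$. An edge is \emph{admissible} if, for some $K$, it lies in $\mathcal E_K$ and $\Lambda(V,\varpi),\Lambda(V^*,\varpi)\le K$.

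We now join two nearby velocities by two admissible edges. Fix an angle $\vartheta\le\frac1{2(M+1)}$ such that $\pi/(2\vartheta)$ is an integer. Let $\Xi$ be an independent copy of $V$, and let $\Theta$ be independent and uniform on $\{7\le|\Theta|\le8\}$. Put
\[
V'=V\cos\vartheta+\Xi\sin\vartheta,\qquad V_{(K)}=V+\frac{K\Theta}{M+1}.
\]
Let $K_*$ be the least integer $K\ge1$ such that $|\Xi|$ and the values of $\Lambda$ at $(V,\varpi)$, $(V',\varpi)$ and $(V_{(K)},\varpi)$ are all at most $K$.

\begin{lemma}\label{TwoStep}
On $\{K_*=K\}$ the edges $(V,V_{(K)},\varpi)$ and $(V',V_{(K)},\varpi)$ are admissible and lie in $\mathcal E_K$. We have $\PP[K_*=K]\le Ce^{-MK^2/10}$. For real $K\ge1$ the laws of both edges, restricted to $\mathcal E_K$, are at most $CK^{-1}e^{16K^2}\kappa$.
\end{lemma}
\begin{proof}
If $|V|,|\Xi|\le K$, then $(M+1)|V-V'|\le K$, and the first claim follows. The density of $V_{(K)}$ with respect to the Maxwellian has $L^2$ norm at most $e^{32K^2/M}$. The second claim therefore follows from Cauchy--Schwarz and Part (3) of Prop.~\ref{Basics}. Given $(V,V',\varpi)$, the Lebesgue density of $V_{(K)}$ is bounded. On $\mathcal E_K$ we have $k\ge cK^{2-d}e^{-(11K/2)^2/2}$ by~\eqref{kernel}, which gives the last claim.
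\end{proof}

\section{Bounds for the displacement}\label{SecMom}

\begin{proposition}\label{Moments}
For $T\ge1$,
\begin{enumerate}
\item $\PP\big[\sup_{|t|\le T}|X_t|>T^{2/3}\big]\le CT^{-50}$,
\item $\E\big[\sup_{|t|\le T}|X_t|^4\big]\le CT^2$.
\end{enumerate}
\end{proposition}

For a function $h$ on edges define
\begin{align*}
I_T^{\rm p}(h)&=\sum_{0<t\le T}h(V_{t-},V_{t+},\varpi_t)-\int_0^T\!dt\int k(V_t,V^*)h(V_t,V^*,\varpi_t)\,dV^*,\\
I_T^{\rm f}(h)&=\sum_{0<t\le T}h(V_{t-},V_{t+},\varpi_t)-\int_0^T\!dt\int k(V_t,V^*)h(V^*,V_t,\varpi_t)\,dV^*.
\end{align*}
The sums run over collisions, and the colliding atom is omitted from $\varpi_t$. Then
\begin{equation}\label{LZ}
I^{\rm f}_T(h)-I^{\rm p}_T(h)=\int_0^T(\dv h)\circ\Phi_t\,dt,\quad\text{where}\quad
\E[g\dv h]=\int h\,\big(g(V,\varpi)-g(V^*,\varpi)\big)\,d\kappa .
\end{equation}

\begin{lemma}\label{Mart}
Let $h$ be bounded and supported in $\mathcal E_K$. Suppose that it depends on $\eta$ only through the atoms within distance $R\ge2$ of $Q$. Put $h^{\rm p}=h\one\{\Lambda^{\rm p}(V,\varpi)\le K\}$ and $h^{\rm f}=h\one\{\Lambda^{\rm f}(V^*,\varpi)\le K\}$. For $p\ge2$ and integer $T$,
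\[
\|I^{\rm p}_T(h^{\rm p})\|_p+\|I^{\rm f}_T(h^{\rm f})\|_p\le C_p\sqrt{RT}\,\|h\|_{L^{2p}(\kappa)} .
\]
\end{lemma}
\begin{proof}
By time reversal it suffices to treat the first term. Let $\mathcal G_t$ be generated by the potentials and the history up to time $t$ of everything within distance $R$ of the ball's center. Let $I_{(j)}$ be the increment of $I^{\rm p}(h^{\rm p})$ over $(j,j+1]$. By~\eqref{escape} the indicator in $h^{\rm p}$ is the same with or without the colliding atom. So $I_{(j)}$ is $\mathcal G_{j+1}$-measurable.

Again by~\eqref{escape}, deleting an atom counted in $I_{(j)}$ does not change any $\mathcal G_{j-R}$-measurable variable. Part (2) of Prop.~\ref{Basics} then gives $\E[I_{(j)}\,|\,\mathcal G_{j-R}]=0$.

The collisions counted belong to distinct atoms. Thus the sum in $I_{(0)}$ is at most $\mathcal N(\sum|h|^{2p})^{1/2p}$ in absolute value, and its $L^p$ norm is at most $C_p\|h\|_{L^{2p}(\kappa)}$. The integral obeys the same bound because $\int k\,dV^*\le C(1+|V|)$. Apply Burkholder's inequality to each residue class of $j$ modulo $\lceil R\rceil+1$.
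\end{proof}

\begin{proof}[Proof of Prop.~\ref{Moments}]
Fix a unit vector $\be$. For every bounded $g$,
\begin{equation}\label{source}
\E\big[(\be\cdot V)\big(g(V,\varpi)-g(V',\varpi)\big)\big]=(1-\cos\vartheta)\,\E[(\be\cdot V)g].
\end{equation}
For an event $E$, define $h[K,E]$ as follows. Weight the probability by $(\be\cdot V)\one_E$, subtract the law of $(V',V_{(K)},\varpi)$ from the law of $(V,V_{(K)},\varpi)$, and take the density with respect to $\kappa$. For the events used below, $h[K,E]$ is supported in $\mathcal E_K$ and bounded by $Ce^{16K^2}$, by Lem.~\ref{TwoStep}.

\medskip\noindent Part (1): Let $T$ be a large integer, $K^2=900M^{-1}\log T$, and $h=h[K,\{|V|,|\Xi|\le K/2\}]$. This function depends only on $(V,V^*)$, and $|h|\le CT^{0.144}$. By~\eqref{source},
\[
\|\dv h-(1-\cos\vartheta)\be\cdot V\|_1\le Ce^{-MK^2/16}\le CT^{-56}.
\]
Hence the time integral over $[0,T]$ of the absolute error is at most one, except with probability $CT^{-55}$.

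Outside another event of this probability, $|V_t|\le K$ on $[0,T]$, and $\Lambda\le K$ at the times $0$ and $T$. Then $|X_t-X_r|\le K|t-r|$ for all $t\in[0,T]$ and $r\in\R$. So $h$ may be replaced by $h^{\rm p}$ and $h^{\rm f}$ in the two terms on the left of~\eqref{LZ}. Lemma~\ref{Mart} bounds their $L^p$ norms by $C_pT^{0.644}$ at each integer time up to $T$. Take $p$ large and use a union bound. Negative times follow by stationarity.

\medskip\noindent Part (2): Let $h_K=h[K,\{K_*=K\}]$. Then $\sum_K\dv h_K=(1-\cos\vartheta)\be\cdot V$, and $h_K=h_K^{\rm p}=h_K^{\rm f}$. Let $h_{K,R}$ be the function obtained from $h_K$ by averaging over the atoms at distance more than $R$.

By Part (1), the events $\{\Lambda\le K'\}$ with $K'\ge1$ are decided during $|t|\le\sqrt R$, except with probability $CR^{-25}$. Except with the same probability, no atom starting beyond distance $R$ is hit in that time. The event $\{K_*=K\}$ involves $K+2$ states. Using Cauchy--Schwarz for the states $(V_{(K')},\varpi)$, we obtain
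\[
\|h_K-h_{K,R}\|_{L^1(\kappa)}\le Ce^{K^2}\min\big(e^{-MK^2/10},R^{-12}\big).
\]
Interpolation with the uniform bound gives
\[
\|h_K-h_{K,R}\|_{L^8(\kappa)}\le Ce^{(17-M/160)K^2}R^{-3/4}.
\]
The norm $\|h_{K,2}\|_{L^8(\kappa)}$ obeys the same bound with $R=2$. Write $h_K=h_{K,2}+\sum_{R\ge2}(h_{K,2R}-h_{K,R})$ with $R$ dyadic, and apply Lem.~\ref{Mart} with $p=4$ to each term. The sums over $K$ and $R$ converge, so $\E|X_T|^4\le CT^2$ for integer $T$. The bound extends to all $T>0$ because $V$ is Gaussian. The maximal version follows by dyadic chaining.
\end{proof}

\section{Dependence of the resolvent on the fast atoms}\label{SecFast}

\subsection{The filtration and the resolvent}

Fix $s_0\in(0,1]$, to be chosen in Lem.~\ref{Perc}; constants may now depend on it. An atom is \emph{slow} if $|v|\le s_0$ and \emph{fast} otherwise. It is \emph{seen} at time $r$ if it is then within distance $2$ of $Q_r$. For $t\ge0$ put
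\[
\mathcal S_t=\{(x,v):\ |v|\le s_0,\text{ or }|x+rv-Q_r|\le2\text{ for some }r\le t\},\qquad
\F_t=\sigma(\theta,U,Q,V,\eta\cap\mathcal S_t).
\]
Thus $\F_t=\Phi_t^{-1}\F_0$ records the slow atoms and the atoms seen by time $t$.

Altering $\eta$ outside $\mathcal S_t$ changes neither the ball's trajectory up to time $t$ nor $\mathcal S_t$. In other words, $\mathcal S_t$ is a stopping set. A Poisson process, conditioned on its restriction to a stopping set with finitely many points, is Poisson on the complement; see~\cite[Appx.~A]{LPY}. We apply this to the fast atoms and the time intervals $[-r,t]$, and let $r\to\infty$. So, given $\F_t$, the atoms outside $\mathcal S_t$ are Poisson. We always use the resulting version of the conditional expectation.

For $0<\lambda\le1$ define
\[
H=\lambda\,\E\Big[\int_0^\infty e^{-\lambda t}f(Q_t)\,dt\,\Big|\,\F_0\Big],\qquad u=H-f(Q),
\]
where $f$ is of one of two types:
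\begin{itemize}
\item[(L)] $f(x)=\be\cdot x$ with $\be\in\R^d$, and $\eps=0$;
\item[(R)] $f(x)=\eps^{-1}\varphi(\theta+\eps x)$ with $\varphi\in C^\infty(\T)$, and $\lambda=\alpha\eps^2$ for a fixed $\alpha>0$. Here we put $\be=0$.
\end{itemize}
In both cases $H=H\circ\tau_y+\be\cdot y$. Let $H_t$ be the right-continuous version of $H\circ\Phi_t$. Then
\[
N_t=H_t-H_0-\lambda\int_0^tu\circ\Phi_r\,dr
\]
is a martingale with stationary increments. Its \emph{energy} is $\vk^2:=\E N_1^2+2\lambda\E u^2$.

If $g_t$ is stationary, then $\E(g_t-g_0)^2=-2\E[g_0(g_t-g_0)]$. Apply this to $u$ in case (L) and to $H$ in case (R), divide by $t$, and let $t\searrow0$. We get
\begin{align}
\text{(L)}&\quad \vk^2=2\E[u\,\be\cdot V]=\lambda^2\int_0^\infty e^{-\lambda t}\E(\be\cdot X_t)^2dt,\label{enL}\\
\text{(R)}&\quad \E N_1^2=2\lambda\E[H(f-H)].\label{enR}
\end{align}
So $\vk$ is bounded uniformly in $\lambda$ and $\eps$. In case (L) this uses Prop.~\ref{Moments}. Doob's inequality and $\min(\lambda L,1)\le\sqrt{\lambda L}$ give
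\begin{equation}\label{flow}
\Big\|\sup_{0\le r\le L}e^{-\lambda r}|H_r-H_0|\Big\|_2\le3\vk\sqrt L .
\end{equation}

\subsection{States with the same future}

Let $\sigma\ge t$ be a hitting time for the ball. Let $\mathcal A\subset\F_t$ be a $\sigma$-algebra containing $(\theta,U)$, and put
\[
\bar H=\E[H_t|\mathcal A],\qquad p=\PP[\sigma<\infty|\mathcal A],\qquad J=\E\big[e^{-\lambda(\sigma-t)}|H_\sigma-\bar H|;\sigma<\infty\,\big|\,\mathcal A\big].
\]

\begin{lemma}\label{Compare}
The following holds for $\omega,\omega'$ outside a null set. Suppose that they have the same $(\theta,U)$ and the same conditional law of $(Q_r)_{t\le r\le\sigma}$ given $\mathcal A$. If $p\le\frac12$, then
\[|\bar H(\omega)-\bar H(\omega')|\le2J(\omega)+2J(\omega').\]
Moreover, for $1\le q<2$,
\begin{equation}\label{Jbound}
\big\|e^{-\lambda(\sigma-t)}(H_\sigma-H_t)\one_{\sigma<\infty}\big\|_q\le C\vk\sum_{L\text{ dyadic}}\sqrt L\;\PP\big[\lfloor L/2\rfloor\le\sigma-t<\infty\big]^{\frac1q-\frac12}.
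\end{equation}
\end{lemma}
\begin{proof}
Optional stopping gives
\[
\bar H\,\E\big[1-e^{-\lambda(\sigma-t)}\big|\mathcal A\big]=\E\Big[\lambda\int_t^\sigma e^{-\lambda(r-t)}f(Q_r)dr\Big|\mathcal A\Big]+\E\big[e^{-\lambda(\sigma-t)}(H_\sigma-\bar H)\big|\mathcal A\big].
\]
The coefficient of $\bar H$ is at least $1-p$. This coefficient and the first term on the right are the same for both states, which proves the first claim. The bound~\eqref{Jbound} follows from~\eqref{flow} and H\"older's inequality.
\end{proof}

\begin{lemma}\label{Stable}
There are functions $\mathfrak t$ and $B$, with $\|\mathfrak t\|_{30}\le C$ and $\|B\|_{5/3}\le C\vk$, such that the following holds outside a null set. Let $\omega,\omega'$ differ only in fast atoms.
\begin{enumerate}
\item If these atoms are never seen at times $r\le0$, then $H(\omega)=H(\omega')$.
\item If they are never seen at times $r\ge0$, then
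$|H(\omega)-H(\omega')|\le\big(\mathfrak t(\omega)+\mathfrak t(\omega')\big)\big(B(\omega)+B(\omega')\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $H$ is $\F_0$-measurable. For Part (2), take a dyadic $t\ge8/s_0$, the $\sigma$-algebra $\mathcal A=\F_t$, and $\sigma=\inf\{r\ge t:|X_r|\ge s_0r/4\}$. Write $p_t,J_t$ for the corresponding quantities. Let $E_t$ be the event that $p_t\le\frac12$ and $|X_{-r}|\le s_0(t+r)/4$ for all $r\ge0$. Part (1) of Prop.~\ref{Moments} and~\eqref{Jbound} give $\PP[E_t^c]\le Ct^{-50}$ and $\|J_t\|_{5/3}\le C\vk$. Let $\mathfrak t$ be the least such $t$ from which on all of the $E_t$ occur, and put
\[B=\sum_t t^{-1}\big(|H_t-H_0|+2J_t\big).\]
These functions have the stated bounds.

Now let $t=\max(\mathfrak t(\omega),\mathfrak t(\omega'))$. The two balls have the same future trajectory. Realize the two conditional laws given $\F_t$ by filling the complements of $\mathcal S_t(\omega)$ and $\mathcal S_t(\omega')$ from one Poisson process. The resulting configurations differ only in fast points of $\mathcal S_0(\omega)\cup\mathcal S_0(\omega')$, and none of these collides during $[0,t]$.

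Such a point passes within distance $2$ of one of the two past trajectories at some time $-r'\le0$. If it met the ball at a time $r\in[t,\sigma)$, then
\[
s_0(r+r')<4+\tfrac14s_0r+\tfrac14s_0(t+r')\le4+\tfrac12s_0(r+r'),
\]
which is impossible for $t\ge8/s_0$. So the trajectories agree up to time $\sigma$. Lemma~\ref{Compare} bounds $|H_t(\omega)-H_t(\omega')|$, and the claim follows from the definition of $B$.
\end{proof}

\subsection{Steering the ball}

Consider an admissible edge, together with an incoming atom $z$ that produces it, distributed according to $\hat\kappa$. Let $t\ge1$, and let $r$ be uniform on $[t,t+1]$. Write $z_{-r}$ for $z$ moved freely backwards by the time $r$. Define the chain
\begin{equation}\label{chain}
\begin{gathered}
\omega_0=(V,\varpi),\qquad \omega_1=\Phi_{-r}\omega_0,\qquad \omega_2=\omega_1\cup\{z_{-r}\},\\
\omega_3=\Phi_{2t+1}\omega_2,\qquad \omega_4=\Phi_{2t+1-r}\,\omega_5,\qquad\omega_5=(V^*,\varpi).
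\end{gathered}
\end{equation}
By~\eqref{escape}, the states $\omega_1,\omega_2$ differ by a fast atom that was never seen. Likewise $\omega_3,\omega_4$ differ by a fast atom that will never be seen. The other three links are pieces of the flow.

\begin{lemma}\label{Velocity}
If $\omega'$ is obtained from $\omega$ by redrawing $V$, then $\|H(\omega)-H(\omega')\|_{10/7}\le C\vk$.
\end{lemma}
\begin{proof}
Take $t=1$ in~\eqref{chain}. By Part (2) of Prop.~\ref{Basics}, the law of $\omega_2$ has density at most $\mathcal N$ with respect to $\PP$. The law of $\omega_0$ has density at most $C(1+|V|)$, and the same holds for $\omega_5$. So all six laws have densities with bounded moments of every order. By~\eqref{flow}, Lem.~\ref{Stable} and H\"older's inequality, $H(V,\varpi)-H(V^*,\varpi)$ has norm at most $C\vk$ in $L^{3/2}$ of $\kappa$ restricted to the admissible edges. Lemma~\ref{TwoStep} then gives
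\[
\|H(V,\varpi)-H(V',\varpi)\|_{10/7}\le C\vk\sum_K e^{-MK^2/300}\,e^{11K^2}\le C\vk .
\]
Rotating the pair $(V,\Xi)$ through the angle $\vartheta$ a total of $\pi/(2\vartheta)$ times turns $V$ into $\Xi$. Each rotation preserves the law of the pair.
\end{proof}

Let $\mathcal H$ be generated by $\theta,U,Q$, the slow atoms, and the atoms within distance $2$ of $Q$. Put $\hat w=H-\E[H|\mathcal H]$.

\begin{proposition}\label{Local}
$\|\hat w\|_{5/4}\le C\vk$.
\end{proposition}
\begin{proof}
For $0<h\le1$ let $\mathcal Z^\pm$ be the set of fast points with $|x-Q|>1+h$ and $\pm(x-Q)\cdot v\ge0$. Let $\omega'$ be $\omega$ with the atoms in $\mathcal Z^+$ resampled. We show that $\|H(\omega)-H(\omega')\|_{5/4}\le C_h\vk$. The same argument with time reversed applies to $\mathcal Z^-$. With $h=1$ and Lem.~\ref{Velocity}, this proves the proposition.

For dyadic $n$, perform $n^4$ steps on both states. In each step redraw $V$, using the same value for both, and then apply $\Phi_{n^{-3}}$. The total time is $n$, and the state after each step has law $\PP$. Let $E_n$ be the event that the ball of $\omega$ stays within $h/2$ of its initial position during these steps, and that its subsequent unmodified motion satisfies $|X_t|<s_0(n+t)-3$ for all $t\ge0$.

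On $E_n$ no atom from $\mathcal Z^+$ is hit during the steps, and none is seen afterwards. The two balls move identically. By~\eqref{flow} and Lems.~\ref{Stable} and~\ref{Velocity},
\[\|(H(\omega)-H(\omega'))\one_{E_n}\|_{10/7}\le Cn^4\vk.\]
We claim that $\PP[E_n^c]\le C_hn^{-50}$. Decomposing according to the first $n$ for which $E_n$ occurs and using H\"older's inequality then gives the bound $C_h\vk\sum_nn^4n^{-5}$, as required.

The condition on the subsequent motion is covered by Prop.~\ref{Moments}. For the confinement, note that the following hold except with a probability smaller than any power of $1/n$:
\begin{enumerate}
\item[(i)] the partial sums of the redrawn velocities, multiplied by $n^{-3}$, are at most $n^{-1/2}$ in norm;
\item[(ii)] the speed of the ball never exceeds $n$;
\item[(iii)] initially and after each step, $\sum|v|\le n^2$, where the sum is over the atoms whose free lines pass within $3$ of the current center within a time $n$, forwards or backwards.
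\end{enumerate}
Put the origin at the initial center, and suppose that $|Q|\le h/4$ after each of the first $j$ steps. By (ii), $|Q|\le h/2$ throughout step $j+1$ when $n$ is large. For any atom, $v\cdot x/|x|$ increases during free flight. At a collision it increases by at least a third of the impulse, because $|Q|\le\frac12$. So the total impulse received by an atom is at most three times the sum of its initial and final speeds. By (iii), the sum of all impulses is at most $6n^2$.

An impulse affects the ball's velocity for a time of at most $n^{-3}$, and the external force is bounded. So after step $j+1$ we have $|Q|\le n^{-1/2}+Cn^{-1}\le h/4$. The claim follows by induction.
\end{proof}

\section{Dependence of the resolvent on the slow atoms}\label{SecSlow}

An \emph{environment} is a triple $\xi=(\theta,U,\zeta)$, where $\zeta$ is a configuration of slow atoms. Under the measure $\bm$ the three components are independent, $\theta$ is uniform, $U$ has law $\mathbf P$, and $\zeta$ is Poisson on all of $\R^d$. The measure $\bm$ is invariant under the shifts $\tau_y$ and under the free streaming $S_t$ of $\zeta$. The environment $\xi_0(\omega)$ of a state, taken with $Q\in[0,1)^d$, has law at most $C\bm$. Given a set $\mathcal Z$ and an independent copy $\zeta'$, we write $\xi^{\mathcal Z}$ for $\xi$ with $\zeta$ replaced by $\zeta'$ on $\mathcal Z$.

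\subsection{Translations}

Put $r_0=10d$. A site $y\in\Z^d$ is \emph{open} if no slow atom lies within $r_0$ of it. When no slow atom lies within $2$ of $Q$, let $G(Q,\xi)$ be the value of $\E[H|\mathcal H]$ on the event that there is no fast atom there either. Let $\bar G(y,\xi)$ be the average of $G(Q,\xi)$ over $Q\in y+[0,1)^d$ with the weight $e^{-U(Q)-W(\theta+\eps Q)}$.

\begin{lemma}\label{Flight}
There is a $\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$, and let $Q$ be uniform on $[0,1)^d$. On the event that $0$ is open, the difference of any two of
\[
G(Q,\xi),\qquad\bar G(0,\xi),\qquad\bar G(\pm e_j,\xi),\qquad\bar G(0,S_\delta\xi)
\]
has $L^{5/4}$ norm at most $C_\delta\vk$.
\end{lemma}
\begin{proof}
For small $\delta$, the collisionless map $V\mapsto Q_\delta$ is a diffeomorphism with Jacobian comparable to $\delta^d$, and the path stays within $1$ of its chord. Let $Q,Q'$ be independent and uniform on $[-1,2]^d$, and choose $V$ so that $Q_\delta=Q'$. Condition the fast atoms not to come within $r_0-1$ of the origin during $[0,1]$.

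On the event that $0$ is open, the resulting state has law at most $C_\delta\PP$. No atom is seen during $[0,\delta]$. By~\eqref{flow} and Prop.~\ref{Local} at the two ends, $G(Q',S_\delta\xi)-G(Q,\xi)$ has $L^{5/4}$ norm at most $C_\delta\vk$. Now average over unit cells.
\end{proof}

The following percolation statement is proved in Sect.~\ref{SecMisc}. It fixes $s_0$.

\begin{lemma}\label{Perc}
If $s_0$ is small, there is a shift-covariant set $\mathcal C(\zeta)$ of open sites with the following properties.
\begin{enumerate}
\item $\mathcal C$ decreases when atoms are added, and $\bm[0\in\mathcal C]\ge\frac34$. The set $\mathcal C(\zeta\cup\zeta')$ is a.s.\ nonempty.
\item Let $\mathsf y(x)$ be the site of $\mathcal C$ nearest to $x$, with a covariant rule for ties. Then $\mathsf y(0)$ and $\mathsf y(e_j)$ are joined by a path of open sites inside a ball about $0$ whose radius has all moments.
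\end{enumerate}
\end{lemma}

Define
\[
F(\xi)=\bar G(\mathsf y(0),\xi),\qquad A^y=\bar G(\mathsf y(y),\xi)-\bar G(\mathsf y(0),\xi)=F\circ\tau_y-F+\be\cdot y .
\]
Sum the bound of Lem.~\ref{Flight} over the edges of the path in Lem.~\ref{Perc} and use H\"older's inequality. This shows that $F\in L^{10/9}(\bm)$ and
\begin{equation}\label{trans}
\|A^y\|_{10/9}\le C\vk|y| .
\end{equation}
Let $\mathcal O$ be the event that $0\in\mathcal C$ and that no atom is within $2$ of $Q$. It has positive probability. By Prop.~\ref{Local} and Lem.~\ref{Flight}, the function $w:=H-F(\xi_0)$ satisfies
\begin{equation}\label{wbound}
\|w\one_{\mathcal O}\|_{5/4}\le C\vk .
\end{equation}

\subsection{Distant receding atoms}

Let $0<s\le1$ and $K\ge2r_0$. Put $\sigma=\inf\{r\ge0:|X_r|\ge\frac12(K/s+sr)\}$. When $0$ is open, let $p(\xi)$ be the conditional probability that $\sigma<\infty$, given the environment and given that no atom is within $2$ of $Q$.

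\begin{lemma}\label{Far}
Suppose that $|x+rv|\ge K/s+sr$ for all $(x,v)\in\mathcal Z$ and $r\ge0$. Then
\[
\big\|\big(\bar G(0,\xi^{\mathcal Z})-\bar G(0,\xi)\big)\one\{0\text{ open},\,p\le\tfrac12\}\big\|_{10/9}\le C\vk\big(1+K^{-3/10}s^{-1}\big).
\]
Moreover, $\int_{\{0\text{ open}\}}p\,d\bm\le CK^{-2}$.
\end{lemma}
\begin{proof}
Part (2) of Prop.~\ref{Moments} gives $\PP[L\le\sigma<\infty]\le C\max(K,s^2L)^{-2}$. This proves the second claim. It also bounds the right side of~\eqref{Jbound}, for $q=10/9$, by $C\vk K^{-3/10}s^{-1}$.

Apply Lem.~\ref{Compare} with $t=0$. Let $\mathcal A\subset\F_0$ be generated by $\xi_0$ and the event that no atom is within $2$ of $Q$. On this event $\bar H=\bar G(0,\xi_0)$ when $0$ is open, and there $\|H_0-\bar H\|_{5/4}\le C\vk$. No atom in $\mathcal Z$ can be hit before time $\sigma$. So $\xi$ and $\xi^{\mathcal Z}$ give the same law for the stopped trajectory.
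\end{proof}

\section{A Liouville theorem}\label{SecLiou}

Take a sequence $H_n$ of resolvents, either of type (L) with a fixed $\be$ and $\lambda_n\to0$, or of type (R) with fixed $\varphi,\alpha$ and $\eps_n\to0$. Objects built from $H_n$ carry the index $n$. Flows and shifts without an index now refer to $\eps=0$. Note that $d\PP^{\eps_n}/d\PP^0\to1$ uniformly.

\subsection{Limits of increments}

The functions $H_n$ need not converge, so we take limits of their differences. Fix a nonprincipal ultrafilter. Call a sequence $g_n$ on a finite measure space \emph{tame} if, for every $\delta>0$, there are sets $E_n$ converging in measure to a set $E$ whose complement has measure less than $\delta$, such that $g_n\one_{E_n}$ is bounded in $L^{10/9}$. The weak limits of $g_n\one_{E_n}$ along the ultrafilter agree on the overlaps of the sets $E$. They therefore define an a.e.\ finite function $\Lim g_n$. This limit is linear, and norms on $E$ are lower semicontinuous under it. The next lemma is proved in Sect.~\ref{SecMisc}.

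\begin{lemma}\label{LimLem}\text{ }
\begin{enumerate}
\item If $g_n$ is tame, then so is $g_n\circ\Psi_n$, and $\Lim(g_n\circ\Psi_n)=(\Lim g_n)\circ\Psi$, in each of the following cases:
\begin{enumerate}
\item $\Psi_n=\Psi$ carries the measure to an absolutely continuous one;
\item $\Psi_n\to\Psi$ in measure, and these maps are injective and preserve the measure up to densities that tend uniformly to one.
\end{enumerate}
\item Conditional expectation given $\F_0$ for the parameter $\eps_n$ converges strongly in $L^2$ to that for $\eps=0$.
\end{enumerate}
\end{lemma}

In particular, identities involving the flows $\Phi^{\eps_n}$ and the corresponding shifts pass to the limit. We denote limits by dropping the index $n$. The sequences $N_{t,n}$, $A_n^y$ and $\hat w_n$ are bounded in $L^2$, $L^{10/9}$ and $L^{5/4}$, respectively. By Lem.~\ref{LimLem}, $N_t$ is a square integrable martingale with stationary increments for the unperturbed flow. It is also the limit of $H_{t,n}-H_{0,n}$, since $\lambda_n\|u_n\|_2\to0$.

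The limit $A^y$ satisfies $A^{y+y'}=A^y+A^{y'}\circ\tau_y$. The pair $(U,\zeta)$ is ergodic under shifts, being the product of an ergodic and a mixing system. So the mean ergodic theorem gives
\begin{equation}\label{slope}
\|A^y-b(\theta)\cdot y\|_{L^1(\bm)}=o(|y|),\qquad b_j(\theta):=\E_\bm[A^{e_j}\,|\,\theta].
\end{equation}
(The ergodic limit in the direction $e_j$ is invariant under every shift, by the cocycle identity.) We call $b$ the \emph{slope}. In case (L) we have $b=\be$, because $F_n$ is integrable and does not depend on $\theta$.

For variables depending on $T$, write $g\approx g'$ if $(g-g')/\sqrt T\to0$ in probability as $T\to\infty$. Put
\[
\mathcal R(\ell,T)=\{(x,v)\text{ slow}:\ |x-rv|\le\ell\text{ for some }r\in[0,T]\}.
\]

\begin{lemma}\label{Resample}\text{ }
\begin{enumerate}
\item The sequence $Z^T_n=F_n\circ S_T-F_n$ is tame. For each fixed $\mu$, we have $Z^T\circ\tau_y\approx Z^T$ uniformly in $|y|\le\mu\sqrt T$.
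\item For $\mathcal R=\mathcal R(\ell,T)$, the sequence $\Delta_n=F_n(\xi^{\mathcal R})-F_n(\xi)$ is tame. If $\ell=\mu\sqrt T$ with $\mu\ge1$ fixed, then $\Delta\approx0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1): Let $T\le\delta_0$. By Lem.~\ref{Perc} and the ergodic theorem, there is a.s.\ a site $y$ in $\mathcal C(\zeta)\cap\mathcal C(S_T\zeta)$. On the event that a given $y$ has this property,
\[
Z^T_n=A^y_n-A_n^y\circ S_T+\bar G_n(y,S_T\xi)-\bar G_n(y,\xi).
\]
This is bounded in $L^{10/9}$ by~\eqref{trans} and Lem.~\ref{Flight}. Larger $T$ follow by addition. Finally, $Z^T\circ\tau_y-Z^T=A^y\circ S_T-A^y$, and~\eqref{slope} applies.

\medskip\noindent Part (2): Let $s\le1$ satisfy $sT\le\ell$ and $s\ell\le1$. Points of $\mathcal R$ with speed less than $s$ lie within $2\ell$ of the origin. Neither $\zeta$ nor $\zeta'$ contains such a point, except with probability $C(s\ell)^d$. The other points of $\mathcal R$ satisfy $x\cdot v/|v|\ge-1/s$. Divide them into $2d$ sets $\mathcal Z$, on each of which $v\cdot\mathbf n\ge|v|/\sqrt d$ for some $\mathbf n=\pm e_j$. We resample these sets one at a time.

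Let $R\ge1$ and $K\ge R+2r_0$. If $y$ is a site within $R$ of $-2\sqrt d\,K\mathbf n/s$, then $\mathcal Z-y$ satisfies the hypothesis of Lem.~\ref{Far}. One of these sites lies in $\mathcal C(\zeta\cup\zeta')$, except with a probability $o_R(1)$ that tends to zero as $R\to\infty$. For such a site,
\[
F_n(\xi^{\mathcal Z})-F_n(\xi)=A^y_n(\xi)-A^y_n(\xi^{\mathcal Z})+\bar G_n(y,\xi^{\mathcal Z})-\bar G_n(y,\xi).
\]
We apply Lem.~\ref{Far} at $y$ on the event $\{p_n\le\frac12\}\cap\{\tilde p\le\frac14\}$. Here $\tilde p$ is defined like $p$, but for $\eps=0$ and with the barrier halved. This event converges in measure to $\{\tilde p\le\frac14\}$. Indeed, trajectories converge on bounded intervals, and late crossings are uniformly unlikely.

So $\Delta_n$ is bounded in $L^{10/9}$ on convergent events whose complements have probability at most
\[
C(s\ell)^d+o_R(1)+CR^dK^{-2}.
\]
This can be made arbitrarily small, so $\Delta_n$ is tame. The slope cancels in the difference of the two terms $A^y$. By~\eqref{slope}, the $L^1$ norm of $\Delta$ on the limiting event is therefore at most
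\[CR^d\big(o(K/s)+1+K^{-3/10}/s\big).\]
Take $s=\gamma/\ell$. Let $T\to\infty$, then $K\to\infty$, then $R\to\infty$, and finally $\gamma\to0$.
\end{proof}

From now on, $\xi$ denotes $\xi_0(\omega)$ completed by an independent Poisson configuration of slow points inside the initial ball. These points take no part in the dynamics. The law of $\xi$ is comparable to $\bm$ from above and below.

\begin{proposition}\label{Sublinear}
The sequence $w_n$ is tame, and $N_T-b(\theta)\cdot X_T\approx Z^T(\xi)$.
\end{proposition}
\begin{proof}
Let $y\in\Z^d$ label the cell that contains $Q_T$. Let $\xi_T$ be the environment of the state at time $T$, shifted by $y$. Put $\Gamma^T_n=F_n(\xi_T)+\be\cdot y-F_n(S_T\xi)$. Then
\begin{equation}\label{decomp}
H_{T,n}-H_{0,n}=w_n\circ\Phi^{\eps_n}_T-w_n+\Gamma_n^T-\Gamma_n^0+Z^T_n(\xi).
\end{equation}

Let $\ell\ge d$, and work on the event $\sup_{[0,T]}|Q_t|<\ell-1$. Let $x'$ be an independent uniform site with $|x'|\le\ell$, and put $x=y+x'$. Every collision takes place within $\ell$ of the origin. Hence $\tau_{x'}\xi_T$ and $\tau_xS_T\xi$ agree outside $\mathcal R=\mathcal R(4\ell,T)$. They become equal when $\mathcal R$ is resampled from the same $\zeta'$. Therefore
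\[
\Gamma_n^T=A_n^x(S_T\xi)-A_n^{x'}(\xi_T)+\Delta_n(\tau_xS_T\xi,\zeta')-\Delta_n(\tau_{x'}\xi_T,\zeta').
\]
The laws of $(x,S_T\xi)$ and $(x',\xi_T)$ are at most $C$ times the product of $\bm$ with the uniform law on $\{|x|\le3\ell\}$. The site $y$ is the same for $\eps_n$ as for $\eps=0$ with probability tending to one. Letting $\ell\to\infty$ shows that $\Gamma_n^T$ is tame.

Now take $\ell=\mu\sqrt T$. By~\eqref{slope} and Lem.~\ref{Resample}, we have $\Gamma^T\approx b\cdot(x-x')\approx b\cdot X_T$ on our event. Its complement has probability $O(\mu^{-4})$ by Prop.~\ref{Moments}, and $\mu$ is arbitrary.

By~\eqref{wbound} and~\eqref{decomp}, $w_n$ is tame on $\Phi_T^{-1}\mathcal O$ for every $T$. Countably many of these sets cover the state space up to a null set, by the ergodicity proved in Appx.~\ref{AppErg}. So $w_n$ is tame. Take the limit in~\eqref{decomp}, and note that $w\circ\Phi_T\approx0$ by stationarity.
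\end{proof}

\subsection{Proof of Thm.~\ref{ThmD}}

\begin{proof}
Take a sequence of type (L); the variable $\theta$ may be dropped. The variable $(N_T-\be\cdot X_T)/\sqrt T$ is bounded in $L^2$. By Prop.~\ref{Sublinear} it is close in probability to a function of $\xi$. It is therefore close in $L^1$ to its conditional expectation given $\xi$. Since $\E[N_T|\xi]=0$, we get
\[
Z^T\approx-g_T,\qquad g_T(\xi):=\E[\be\cdot X_T\,|\,\xi].
\]
We show that $g_T\approx0$. Since $\|g_T\|_4\le C\sqrt T$, Part (1) of Lem.~\ref{Resample} gives
\begin{equation}\label{ginv}
\sup_{|y|\le\mu\sqrt T}\|g_T\circ\tau_y-g_T\|_2=o(\sqrt T)\qquad\text{for every }\mu .
\end{equation}

Let $\Pi_y$ be conditional expectation under $\bm$ given $U$ and the atoms whose lines pass within $\mu\sqrt T$ of $y$. No other slow atom affects the ball while $|Q_t|<\mu\sqrt T-1$. Hence, for large $T$, Prop.~\ref{Moments} gives $\|g_T-\Pi_0g_T\|_2\le C\mu^{-1}\sqrt T$. By~\eqref{ginv} the same holds for $\Pi_y$, up to $o(\sqrt T)$, when $y=\lceil10\mu\sqrt T\rceil e_j$ and $j=1,2$. No line meets all three of these balls. So the product of the three commuting projections is conditional expectation given $U$. As $\mu$ is arbitrary,
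\[\|g_T-\bar g_T\|_2=o(\sqrt T),\qquad\bar g_T(U):=\E[\be\cdot X_T|U].\]

Let $y$ label the cell of $Q_T$. Following the flow for time $T$ and reversing all velocities preserves $\PP$. This map sends $X_T$ to $-X_T$ and $U$ to $\tau_yU$. Hence
\[
\E\bar g_T^2=\E[\be\cdot X_T\,\bar g_T(U)]=\tfrac12\E\big[\be\cdot X_T\big(\bar g_T(U)-\bar g_T(\tau_yU)\big)\big].
\]
The function $\bar g_T$ also satisfies~\eqref{ginv}. With $x'$ as in the previous proof, we get
\[\bar g_T(\tau_yU)\approx\bar g_T(\tau_{y+x'}U)\approx\bar g_T(U).\]
The $L^4$ bounds now give $\E\bar g_T^2=o(T)$. We conclude that
\begin{equation}\label{martapprox}
\be\cdot X_T\approx N_T .
\end{equation}

Both $|X_T|^2/T$ and $N_T^2/T$ are uniformly integrable. For the martingale this follows by truncating its increments and using Burkholder's inequality. So~\eqref{martapprox} holds in $L^2$. Let $N^{(j)}$ be the martingale for $\be=e_j$. Then $\E[X_T\otimes X_T]/2T$ converges to the matrix $D_{ij}=\frac12\E[N^{(i)}_1N_1^{(j)}]$. The matrix $\E[V_0\otimes V_t]$ is symmetric by time reversal. The Green--Kubo formula therefore follows from~\eqref{enL} by polarization, and $\vk_n^2\to2\be\cdot D\be$.

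Finally, the mean of $A_n^{e_j}$ is $\be\cdot e_j$. So~\eqref{trans} gives $|\be|\le C\vk_n$, and $D$ is positive definite.
\end{proof}

\subsection{The slope determines the energy and the current}

\begin{theorem}\label{Liouville}
For any sequence of type (R), with slope $b(\theta)$,
\[
\E N_1^2=2\int b\cdot Db\,d\nu\qquad\text{and}\qquad\E[V\hat w\,|\,\theta]=Db(\theta).
\]
\end{theorem}
\begin{proof}
Let $\hat w^{(j)}$ be the limit $\hat w$ for the sequence that defines $N^{(j)}$. Put
\[N^\circ=N-\sum_jb_jN^{(j)},\qquad\hat w^\circ=\hat w-\sum_jb_j\hat w^{(j)}.\]
We may restrict $\theta$ to a set on which $b$ is bounded.

By Prop.~\ref{Sublinear} and~\eqref{martapprox}, $N^\circ_T\approx Z^T(\xi)$. Also $\E[N_T^\circ|\xi]=0$, and $N_T^\circ/\sqrt T$ is bounded in $L^2$. As before, it follows that $\|N^\circ_T\|_{3/2}=o(\sqrt T)$. Burkholder's inequality and the concavity of $x\mapsto x^{3/4}$ give $\|N_T^\circ\|_{3/2}\ge c\sqrt T\|N_1^\circ\|_{3/2}$ for integer $T$. Hence $N^\circ=0$, which proves the first identity.

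Next consider the edges that are admissible for $\eps=0$. Fix $t$, and form the chain~\eqref{chain} with the flow $\Phi^{\eps_n}$. Outside a set whose measure tends to zero, the inserted atom still collides exactly once, and it is at distance more than $2$ when it is inserted and deleted. In each of the pairs $(\omega_0,\omega_5)$, $(\omega_1,\omega_2)$ and $(\omega_3,\omega_4)$, the two states then have the same $\mathcal H$-data. Telescoping $H_n$ along the chain gives
\begin{equation}\label{tele}
\hat w_n(\omega_0)-\hat w_n(\omega_5)=\big[\hat w_n(\omega_1)-\hat w_n(\omega_2)\big]+\big[\hat w_n(\omega_3)-\hat w_n(\omega_4)\big]+\text{three increments of $H_n$ along the flow}.
\end{equation}
Lemma~\ref{LimLem} applies to each term. For $\omega_2$, note that $(\omega_0,z,r)\mapsto(\omega_1,z_{-r})$ is injective. By Part (2) of Prop.~\ref{Basics} it carries $d\hat\kappa\,dr$ to a restriction of the product of $\PP$ with the intensity of the gas.

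Take the limit in~\eqref{tele}, and subtract the same identities for the $\hat w^{(j)}$ multiplied by $b_j$. The flow increments cancel because $N^\circ=0$. As $t\to\infty$, the two brackets tend to zero in measure by Lem.~\ref{HopfLem}. So $\hat w^\circ$ takes the same value at both ends of almost every admissible edge. By Lem.~\ref{TwoStep} and repeated rotation, $\hat w^\circ$ does not depend on $V$. Hence $\E[V\hat w^\circ|\theta]=0$.

Since $V$ is centered and independent of $\mathcal H$, we have $\E[V\hat w_n^{(j)}]=\E[Vu^{(j)}_n]$. This tends to $De_j$ by Thm.~\ref{ThmD}, and the second identity follows.
\end{proof}

\section{Convergence to the Smoluchowski equation}\label{SecConv}

\subsection{Limiting behavior of the resolvent}

Let $\mathcal L=e^W\nabla\cdot(e^{-W}D\nabla)$ on $\T$. This is the generator of the diffusion in Thm.~\ref{ThmMain}. Put $Y^\eps_t=\theta+\eps Q_{t/\eps^2}$. For $H$ of type (R), define
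\[
\mathsf v_\eps=\eps H=\alpha\,\E\Big[\int_0^\infty e^{-\alpha t}\varphi(Y^\eps_t)\,dt\,\Big|\,\F_0\Big].
\]

\begin{proposition}\label{Resolvent}
As $\eps\searrow0$, the function $\mathsf v_\eps$ converges in $L^2$ to $\big(\alpha(\alpha-\mathcal L)^{-1}\varphi\big)(\theta)$.
\end{proposition}
\begin{proof}
Take any sequence $\eps_n\to0$. Both $\eps_nH_n$ and $\eps_nF_n$ are bounded by $\|\varphi\|_\infty$. By~\eqref{trans}, the limit $\mathsf v=\Lim\eps_nF_n$ is shift invariant, so it is a function of $\theta$. It is also the weak limit of $\mathsf v_{\eps_n}$, since $w_n$ is tame. For smooth $\psi$,
\[
\int\psi(\theta)A_n^{e_j}\,d\bm=\int\frac{\psi(\theta-\eps_ne_j)-\psi(\theta)}{\eps_n}\,\eps_nF_n\,d\bm .
\]
Hence the slope is $b=\nabla\mathsf v$. By Thm.~\ref{Liouville}, $\mathsf v$ lies in the Sobolev space $H^1(\T)$.

The expectation $\E[\psi(\theta+\eps Q_t)H_t]$ does not depend on $t$. Differentiating at $t=0$ gives
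\[
\alpha\,\E[\psi\,(\varphi-\mathsf v_\eps)]=\E[\nabla\psi\cdot V\,H]=\E[\nabla\psi\cdot V\,\hat w],
\]
where $\varphi,\psi$ and $\nabla\psi$ are evaluated at $\theta+\eps Q$. By Thm.~\ref{Liouville}, the limit of this identity is
\begin{equation}\label{weak}
\alpha\int\psi(\varphi-\mathsf v)\,d\nu=\int\nabla\psi\cdot D\nabla\mathsf v\,d\nu .
\end{equation}
Thus $\mathsf v=\alpha(\alpha-\mathcal L)^{-1}\varphi$.

It remains to show that the convergence is strong. By~\eqref{enR}, $\E N_{1,n}^2=2\alpha\E[\mathsf v_{\eps_n}(\varphi-\mathsf v_{\eps_n})]$. Lower semicontinuity and Thm.~\ref{Liouville} give
\[
\int\nabla\mathsf v\cdot D\nabla\mathsf v\,d\nu\le\alpha\int\mathsf v\varphi\,d\nu-\alpha\Lim\|\mathsf v_{\eps_n}\|_2^2 .
\]
Comparing with~\eqref{weak} for $\psi=\mathsf v$, we get $\Lim\|\mathsf v_{\eps_n}\|^2_2\le\|\mathsf v\|_2^2$. So the convergence along the ultrafilter is strong. The limit does not depend on the sequence, and the claim follows.
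\end{proof}

\subsection{Proof of Thm.~\ref{ThmMain}}

\begin{proof}
First let $W$ be periodic, and suppose that $(Y_0,Q_0,V_0)$ has a bounded density with compact support. The initial law then has a uniformly bounded, $\F_0$-measurable density with respect to $\PP^\eps$. The processes $Y^\eps$ are tight by Part (2) of Prop.~\ref{Moments}.

Let $Y$ be a limit point, regarded as a process on $\T$. By Prop.~\ref{Resolvent} and the stationarity of $\PP^\eps$,
\[
\E\Big[\int_0^\infty e^{-\alpha t}\varphi(Y_{r+t})\,dt\,\Big|\,Y_{r'},\,r'\le r\Big]=\big((\alpha-\mathcal L)^{-1}\varphi\big)(Y_r)
\]
for all $r\ge0$, $\alpha>0$ and smooth $\varphi$. By uniqueness of Laplace transforms, $Y$ is the Markov process with generator $\mathcal L$. The paths are continuous, so the convergence lifts to $\R^d$.

For general $W$, choose a periodic function that agrees with $W$ on the ball of radius $R$. The two dynamics coincide until $Y^\eps$ leaves this ball. The limiting diffusion is unlikely to leave it within a given time when $R$ is large, so the convergence follows. A general initial density is approximated in total variation by bounded, compactly supported ones.

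Finally, we check that the dynamics for a nonperiodic $W$ exists for all times. The periodic modification can be chosen with period $O(R)$ and size $O(R)$. A bounded, compactly supported initial law is then at most $Ce^{CR}$ times the corresponding $\PP^\eps$. For fixed $\eps$ and a fixed time, Part (3) of Prop.~\ref{Basics} bounds the exit probability by $Ce^{CR-cR^2}$, and this tends to zero.
\end{proof}

\section{Miscellaneous proofs}\label{SecMisc}

\begin{proof}[Proof of Prop.~\ref{Basics}]
Parts (1) and (2): The construction is the usual one; compare~\cite{DGL}. Fix the potentials and enclose the system in a large reflecting container. For finitely many particles the flow exists off a null set, has isolated transversal collisions, and preserves the Gibbs measure~\cite{MPPP}. The mean number of collisions is the flux of this measure through the collision surface.

Normalize the grand canonical measure so that, away from the walls, the ball has density $e^{-U(Q)-W(\theta+\eps Q)}$. Suppose that the ball starts in a given cell and travels a large distance $R$ within time $T$. By Jensen's inequality,
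\[\int_0^Te^{M|V_t|^2/4}\one\{|X_t|\le R\}\,dt\ge Te^{MR^2/4T^2}.\]
By invariance, this happens on a set of measure at most $CR^de^{-MR^2/4T^2}$, uniformly in the container. Only finitely many atoms have free lines that reach a bounded region within time $T$. So the trajectory stabilizes as the container grows, and the invariance and the flux formula pass to the limit. Averaging over the stationary potential and identifying the cells gives the statements for $\PP$.

\medskip\noindent Part (3): The first bound is the maximal ergodic inequality applied to $e^{M|V|^2/4}$, which has mean $2^{d/2}$. For the second, either $V_0$ or some outgoing velocity of the ball must exceed $K-C$ in norm, and Part (2) applies. If $\sup_{[0,2]}|X_t|\le R$, then $\mathcal N$ is at most a Poisson variable with mean $C(1+R)^d$. This gives the moments.

\medskip\noindent Part (4): In a bounded time interval, almost every trajectory has finitely many collisions, all transversal, and no other contacts. Such a trajectory depends continuously on the force.
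\end{proof}

\begin{proof}[Proof of Lem.~\ref{Perc}]
Call two distinct sites $*$-adjacent if their distance in the maximum norm is one. The closed sites form a finitely dependent field whose density tends to zero with $s_0$. For small $s_0$, Peierls' argument shows that the $*$-clusters of closed sites have exponential tails. The same holds for $\zeta\cup\zeta'$.

Let $\mathcal C$ be the set of sites that lie in the infinite component of $\Z^d\setminus\mathcal K$ for every closed cluster $\mathcal K$. Part (1) follows. Up to probability $Ce^{-cn}$, membership in $\mathcal C$ is decided within distance $n$. Testing $n$ well separated sites shows that $|\mathsf y(0)|$ has stretched exponential tails.

We use Kesten's lemma, in the form proved in~\cite{Timar}: if $d\ge2$ and $\mathcal K$ is finite and $*$-connected, then the sites in the infinite component of $\Z^d\setminus\mathcal K$ that are $*$-adjacent to $\mathcal K$ form a connected set. For a closed cluster, these sites are open. Take a shortest lattice path from $\mathsf y(0)$ to $\mathsf y(e_j)$. Let $\mathcal K$ be the first closed cluster that it meets. Replace the part between its first and last visits to $\mathcal K$ by a detour through this boundary, and continue in the same way. The result is an open path that stays next to the original path and the clusters that meet it. This proves Part (2).
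\end{proof}

\begin{proof}[Proof of Lem.~\ref{LimLem}]
Part (1): In case (a), restrict to a set on which the density is bounded. There, composition is a bounded operator on $L^{10/9}$.

In case (b), let $\chi$ be a bounded test function, and extend $\chi\circ\Psi_n^{-1}$ by zero outside the image. Testing against bounded continuous functions shows that it converges weakly to $\chi\circ\Psi^{-1}$. The $L^2$ norms also converge, so the convergence is strong in every $L^p$ with $p<\infty$. Pair this function with $g_n\one_{E_n}$. The sets $\Psi_n^{-1}E_n$ converge in measure by Lusin's theorem.

\medskip\noindent Part (2): It suffices to consider bounded functions that depend on $\eta$ only through a bounded region of phase space. The conditional expectation resamples the part of this region outside $\mathcal S_0$. By Part (1) of Prop.~\ref{Moments}, fast points of the region can be seen only during a bounded time interval, up to a probability that is small uniformly in $\eps$. On that interval the trajectories converge. So, within the region, the symmetric difference of the two sets $\mathcal S_0$ has intensity tending to zero in probability. It contains no atom with probability tending to one.
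\end{proof}

\appendix
\section{Ergodicity}\label{AppErg}

Here $\eps=0$ and $\theta$ is fixed. We begin with the usual first step of Hopf's argument.

\begin{lemma}\label{HopfLem}
Let $g$ be measurable, and let $(\omega,\omega')$ be a pair of states whose laws are absolutely continuous with respect to $\PP$. Suppose that they differ only in atoms that never collide at positive times, and that the least distance of these atoms from the ball tends to infinity. Then $g(\Phi_t\omega)-g(\Phi_t\omega')\to0$ in measure as $t\to\infty$. The same holds with time reversed.
\end{lemma}
\begin{proof}
The claim is clear if $g$ depends only on the atoms within a bounded distance of the ball. Such functions are dense for convergence in probability. The error of the approximation is uniform in $t$, because the flow preserves $\PP$.
\end{proof}

\begin{theorem}
The flow $\Phi^0$ is ergodic.
\end{theorem}
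\begin{proof}
Let $g$ be invariant. By Lem.~\ref{HopfLem} and the chain~\eqref{chain}, it takes the same value at both ends of almost every admissible edge. By Lem.~\ref{TwoStep} and repeated rotation, it does not depend on $V$. It is then unchanged by the steps in the proof of Prop.~\ref{Local}.

On the event $E_n$ in that proof, Lem.~\ref{HopfLem} applies to the two final states, and $\PP[E_n]\to1$. So $g$ is unchanged when $\mathcal Z^+$ or $\mathcal Z^-$ is resampled. This holds for all $h,s_0\in(0,1]$, so $g$ depends only on $(U,Q)$. The collisionless flights in the proof of Lem.~\ref{Flight} show that $g$ does not depend on $Q$. It is thus a shift invariant function of $U$, and it is constant by List~\ref{Assume}.
\end{proof}

\end{document}
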